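# Norm varieties, symbols, and the Izhboldin–Vishik conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an anisotropic quadratic form $q$ with maximal splitting and $2^n+2^{n-2}<\dim q\le 2^{n+1}$ is a Pfister neighbour, as conjectured by Izhboldin and Vishik. We also prove Vishik's conjecture that binary summands of motives of quadrics are twists of Rost motives. Both follow from a general theorem: a mod 2 Galois cohomology class of degree $n+1$ that is split by a $\nu_n$-variety is a symbol.

## 1. Introduction

All fields have characteristic different from 2. We write $H^k(F)=H^k(F,\mathbb Z/2)$, and $H^k(L/F)$ for the kernel of $H^k(F)\to H^k(L)$. A *symbol* is a class $(a_1)\cup\dots\cup(a_k)$.

An anisotropic form $q$ with $2^n<\dim q\le 2^{n+1}$ has first Witt index $i_1(q)\le \dim q-2^n$ [Ho]. It has *maximal splitting* if equality holds. Pfister neighbours have maximal splitting. Hoffmann asked when the converse holds, and showed that it fails in dimension $2^n+2^{n-2}$. Izhboldin and Vishik conjectured that it holds whenever $\dim q>2^n+2^{n-2}$ [IV, Conjecture 1.6].

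**Previous results.** The conjecture was known for $n\le3$ (Hoffmann, Izhboldin) and for $\dim q\ge 2^{n+1}-7$ [IV]. Using work of Laghribi, O'Shea [OS, §4] proved it for $\dim q\ge 2^{n+1}-10$ under conditions on Clifford algebras. For all $n$, Izhboldin and Vishik attached to such a form a binary motive and a nonzero class in $H^{n+1}(F(q)/F)$. What remained was to show that this class is a symbol.

This is part of two broader conjectures.

- Vishik [Vi1, Conjecture 4.21] conjectured that binary summands of motives of quadrics are twists of Rost motives. This was known for Rost projectors on quadrics of dimension at most 7 [Ka1], and over number fields [BSZ].
- A class that has a norm variety is conjectured to be a symbol (see [Se, §4]). For quadrics this was known in degrees at most 4 (see [KRS]).

**New results.** We prove the Izhboldin–Vishik conjecture, Vishik's conjecture, and the norm variety conjecture at the prime 2.

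For $n\ge1$, a *$\nu_n$-variety* is a smooth projective geometrically integral variety $X$ of dimension $b=2^n-1$ with $\deg s_b(T_X)\equiv2\pmod 4$, where $s_b$ is the additive characteristic class. A smooth quadric of dimension $b$ is an example, since for it this number is $2(b+2-2^b)$.

**Theorem A.** *If $X$ is a $\nu_n$-variety over $F$, then every element of $H^{n+1}(F(X)/F)$ is a symbol.*

**Theorem B.** *Let $q$ be anisotropic, with $2^n<\dim q\le2^{n+1}$ and $n\ge1$. Then $q$ is a Pfister neighbour in each of the following cases:*

(a) *$H^{n+1}(F(q)/F)\ne0$;*

(b) *$i_1(q)>i_t(q)$ for all $t>1$;*

(c) *$n\ge2$, $\dim q>2^n+2^{n-2}$, and $q$ has maximal splitting.*

**Theorem C.** *Let $N$ be a direct summand of the mod 2 Chow motive of an anisotropic quadric. Suppose that over $\bar F$ it is the sum of two Tate motives, of weights $j$ and $j+b$ with $b>0$. Then $N$ is the $j$-th Tate twist of the Rost motive of a Pfister form over $F$.*

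An ingredient of independent interest is the following.

**Theorem D.** *If $k\ge1$ and $\dim q>2^k$, then $H^k(F)\to H^k_{\rm nr}(F(q)/F)$ is bijective.*

Injectivity is due to Orlov, Vishik and Voevodsky [OVV]. Surjectivity was studied for $k\le4$ in [KRS], and appears to be new for general $k$.

**Idea of the proof.** Over any extension where a class $\alpha$ becomes a symbol, it has a canonical lift to the Witt ring, namely its Pfister form. We construct a Witt class over $F$ that agrees with all these lifts modulo $I^k$, by induction on $k$. The error in degree $k$ can be constructed explicitly after passing to function fields of forms of dimension greater than $2^k$. Theorem D then descends it to $F$. In the limit we obtain an exact lift, and show that it is similar to a Pfister form.

## 2. Conventions and quoted results

### Quadratic forms

We use the standard theory in [EKM], and in particular the following facts.

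**(Q1)** The invariant $e_k:I^k(F)/I^{k+1}(F)\to H^k(F)$ is an isomorphism. Every nonzero class in $H^k(F)$ becomes a nonzero symbol over some extension [V2], [OVV].

**(Q2)** (Arason–Pfister.) A nonzero anisotropic form in $I^k$ has dimension at least $2^k$. If equality holds, it is similar to a Pfister form. Hence each symbol is the invariant of a unique Pfister form.

**(Q3)** (Subform theorem.) If an anisotropic Pfister form is hyperbolic over $F(\psi)$, then $\psi$ is similar to a subform of it.

### Motivic cohomology

Motives, Chow groups $\mathrm{Ch}$ and motivic cohomology $H^{p,w}$ have coefficients $\mathbb F_2$. Over an imperfect field we make motivic constructions over the perfect closure. This does not change Witt rings, Galois cohomology or mod 2 Chow groups. For Steenrod operations in positive characteristic, see [V1], [HKØ].

We call $w$ the *weight* and $p-w$ the *level*. Let $\tau\in H^{0,1}(F)$ and $\rho=(-1)\in H^{1,1}(F)$ be the usual classes. The comparison map $\mathrm{cl}:H^{p,w}\to H^p_{\text{ét}}$ sends $\tau$ to 1. It is bijective for $p\le w$ and injective for $p=w+1$ [V2].

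**(M1)** [V1] The Milnor operations $Q_i$ have bidegree $(2^{i+1}-1,2^i-1)$, commute, and square to zero. The difference $Q_i(xy)-Q_i(x)y-xQ_i(y)$ is a sum of terms $\rho^h\,Q_I(x)\,Q_J(y)$, where $h>0$ and $Q_I,Q_J$ are nonempty products of operations $Q_l$ with $l<i$. Modulo $\rho$, one has $Q_{i+1}=[Q_i,Sq^{2^{i+1}}]$.

**(M2)** [V3], [HKØ, §3] For $p>2w$, the motive of the Eilenberg–Mac Lane space representing $\tilde H^{p,w}$ is a direct sum of Tate motives $\mathbb F_2(w')[p']$.

**(M3)** [GW] There are natural operations $S^a:\tilde H^{p,w}\to\tilde H^{p+a,2w}$, the simplicial Steenrod squares, with $\mathrm{cl}\circ S^a=Sq^a_{\text{ét}}\circ\mathrm{cl}$. Unlike Voevodsky's operations, they double the weight.

### Čech objects

Let $X$ be smooth, projective and geometrically integral. Let $\mathcal X=\mathcal X_X$ denote its Čech simplicial scheme, or the motive of this scheme. Let $\tilde{\mathcal X}$ be the cofibre of $\mathcal X_+\to S^0$. We use the following standard properties (see [V2, §4 and Appendix B] and [Se, §3]).

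- The space $\tilde{\mathcal X}\wedge X_+$ is contractible.
- The motive $\mathcal X$ depends only on the class of extensions over which $X$ has a zero-cycle of odd degree.
- Suppose a motive $N$ satisfies $N\otimes\mathcal X=N$. Then $\mathrm{Hom}(N,N'\otimes\mathcal X)=\mathrm{Hom}(N,N')$ for all $N'$. Moreover $N=0$ if $N_L=0$ whenever $X(L)\neq\emptyset$.
- The cohomology of $\tilde{\mathcal X}$ vanishes in levels $\le1$, and $\tilde H^{p+1,w}(\tilde{\mathcal X})=H^{p,w}(\mathcal X)$ for $p>w$.

The cone of $\tau:\mathbb F_2(k-1)\to\mathbb F_2(k)$ is $\mathcal H^k[-k]$, where $\mathcal H^k$ is the unramified cohomology sheaf. By the vanishing in levels $\le1$, we have $\tilde H^0(\tilde{\mathcal X},\mathcal H^k)=\tilde H^{k+1,k-1}(\tilde{\mathcal X})$, and $\tilde H^1(\tilde{\mathcal X},\mathcal H^k)$ embeds in $\tilde H^{k+2,k-1}(\tilde{\mathcal X})$. So there is an exact sequence, natural in $F$:

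$$0\to\tilde H^{k+1,k-1}(\tilde{\mathcal X})\to H^k(F)\to H^0(\mathcal X,\mathcal H^k)\xrightarrow{\ o\ }\tilde H^{k+2,k-1}(\tilde{\mathcal X}).\tag{1}$$

Here $H^0(\mathcal X,\mathcal H^k)$ consists of the unramified classes in $H^k(F(X))$ whose two pullbacks to $F(X\times X)$ agree.

### Motives of quadrics

Write $\{j\}=(j)[2j]$. If $\dim X=b>0$, a *Rost summand* of $X$ is a direct summand $R$ of $M(X)$ such that $R_L\cong\mathbb F_2\oplus\mathbb F_2\{b\}$ whenever $X(L)\neq\emptyset$.

**(M4)** ([IV]; see also [Vi1, §4] and [KM].) Let $q$ be anisotropic, with $\dim q\ge3$ and $i_1(q)>i_t(q)$ for all $t>1$. Then $\dim q-i_1(q)=2^m$ for some $m\ge1$, and the quadric of every $(2^m+1)$-dimensional subform has a Rost summand. For Pfister forms this is Rost's theorem.

**(M5)** (Excellent connections [Vi2].) Suppose two Tate motives lie in the same indecomposable summand of an anisotropic excellent quadric. Then they do so for every anisotropic quadric of that dimension.

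**(M6)** (Degree formula [Me].) Let $h:X\dashrightarrow Y$ be a rational map of smooth projective varieties of dimension $b=2^n-1$, where $Y$ has no zero-cycle of odd degree. Then
$$\tfrac12\deg s_b(T_X)\equiv\deg(h)\cdot\tfrac12\deg s_b(T_Y)\pmod 2.$$

## 3. A vanishing theorem

Fix a $\nu_n$-variety $X$ and put $b=2^n-1$. Call a pointed motivic space $\mathcal Y$ *$X$-null* if $\mathcal Y\wedge X_+$ is contractible. This property is preserved by smashing with any pointed space.

**Theorem 3.1.** *If $\mathcal Y$ is $X$-null, then $\tilde H^{p,w}(\mathcal Y)=0$ for all $w<n$ and all $p$.*

We need three lemmas. The first is a variant of Voevodsky's vanishing theorem for Margolis homology [V2, §3].

**Lemma 3.2.** *Let $\mathcal Y$ be $X$-null. Put $A=A_0=\tilde H^{*,*}(\mathcal Y)$ and $A_j=Q_{j-1}\cdots Q_0A$. For $0\le j\le n+1$ we have $A_j=\bigcap_{i<j}\ker Q_i$, and the complex $(A_j,Q_i)$ is exact for $j\le i\le n$.*

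*Proof.* By [V2, Theorem 2.11], there are a vector bundle $V$ on $X$ representing the stable normal bundle and a map $S^{2r,r}\to\mathrm{Th}(V)$ inducing the degree map, where $r=b+\operatorname{rk}V$. Let $\mathcal Z$ be its cofibre.

Let $v\in\tilde H^{2r+1,r}(\mathcal Z)$ be the class coming from $S^{2r+1,r}$. The long exact sequence shows that $v$ spans the part of $\tilde H^{p,w}(\mathcal Z)$ with $p>2w$. The Thom class lifts to a class $t_n\in\tilde H^{2(r-b),r-b}(\mathcal Z)$, and $Q_nt_n=v$ by [V4, Lemma 4.1].

Define $t_i=Sq^{2^{i+1}}t_{i+1}$ for $i=n-1,\dots,0$. For degree reasons, $Q_lt_i=0$ for $l\ne i$, and $Q_lv=0$ for all $l$. Also $\tilde H^{2r,r-1}(\mathcal Z)=0$, so there is no nonzero multiple of $\rho$ in the bidegree of $v$. The commutator relation in (M1) therefore gives $Q_it_i=v$ for all $i\le n$.

By the Thom isomorphism, $\mathcal Y\wedge\mathrm{Th}(V)$ has zero cohomology. Hence multiplication by $v$ is an isomorphism from $A$ to $\tilde H^{*,*}(\mathcal Y\wedge\mathcal Z)$. Suppose $Q_ix=0$, and write $xt_i=x'v$. Applying $Q_i$ gives $xv=Q_i(x')v$, so $x=Q_ix'$. This proves the case $j=0$.

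Assume the lemma for some $j\le n$. Then $A_{j+1}=A_j\cap\ker Q_j$, and
$$0\to A_{j+1}\to A_j\xrightarrow{Q_j}A_{j+1}\to0$$
is exact. For $j<i\le n$, the long exact sequence shows that the $Q_i$-homology of $A_{j+1}$ is periodic, with a period of weight $2^i-2^j>0$. It vanishes in negative weights, so it is zero. ∎

Let $Q_i^{\text{ét}}$ denote the classical Milnor operations, acting on étale cohomology.

**Lemma 3.3.** *If $\sqrt{-1}\in F$, then $\mathrm{cl}(Q_ix)=Q_i^{\text{ét}}\mathrm{cl}(x)$ for every motivic cohomology class $x$.*

*Proof.* Here $\rho=0$, so both kinds of Milnor operation are derivations. Both sides are unchanged when $x$ is multiplied by $\tau$. Both commute with simplicial suspension and with $\mathbb G_m$-suspension. We may therefore assume that $x$ has bidegree $(p,p)$ with $p>2^{i+1}$.

The space representing $H^{p,p}$ is étale-locally equivalent to the constant space $K(\mathbb Z/2,p)$. So its étale cohomology is $H^*(F)\otimes H^*_{\rm top}(K(\mathbb Z/2,p))$. By Serre's computation, this embeds in degrees below $2p$ into
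$$H^*_{\text{ét}}((B\mu_2)^p)=H^*(F)[u_1,\dots,u_p],$$
by evaluation on the product $u_1\cdots u_p$ of the standard classes of bidegree $(1,1)$.

It thus suffices to check the formula on one such class $u$. We have $Q_iu=(Q_0u)^{2^i}$ and $u^2=\tau Q_0u$, so both sides equal $\mathrm{cl}(u)^{2^{i+1}}$. ∎

The next lemma lets us use this comparison over any field. Put $F'=F(\sqrt{-1})$. Let $C$ be the cofibre of the pointed map $S^0\to\mathbb G_m$ given by $-1$. Let $e\in\tilde H^{1,0}(C)$ be the class coming from $C\to S^1$.

**Lemma 3.4.** *Let $\mathcal K$ represent $\tilde H^{p,w}$, where $p>2w$. Then*
$$\mathrm{cl}':\tilde H^{a,a'}(\mathcal K\wedge C)\to\tilde H^a_{\text{ét}}\big((\mathcal K\wedge C)_{F'}\big)$$
*is injective for all $a,a'$.*

*Proof.* By (M2), it suffices to prove this with $C$ in place of $\mathcal K\wedge C$. Consider the exact sequence
$$H^{a-2,a'-1}(F)\xrightarrow{\rho}H^{a-1,a'}(F)\to\tilde H^{a,a'}(C)\to H^{a-1,a'-1}(F).$$
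If $a>a'+1$, the third group is zero. Otherwise $\mathrm{cl}$ is bijective on the first two groups and injective on the last. So it is injective on the third.

Next, $\tilde H^a_{\text{ét}}(C)=H^{a-1}(F,U)$, where $U$ is the extension of $\mathbb F_2$ by $\mathbb F_2$ with class $(-1)$. If $F'\ne F$, then $U=\mathbb F_2[\mathrm{Gal}(F'/F)]$. By Shapiro's lemma, restriction to $F'$ is injective on $H^*(F,U)$. ∎

*Proof of Theorem 3.1.* Suppose not, and let $w<n$ be the least weight in which $\mathcal Y$ has nonzero cohomology. Put $m=w+1\le n$. By exactness of $Q_0$, there is $x\in\tilde H^{p,w}(\mathcal Y)$ with $Q_0x\ne0$. After simplicial suspension we may assume $p>2w$.

Put $A=\tilde H^{*,*}(\mathcal Y\wedge C)$. Lemma 3.2 applies to $A$. The space $\mathcal Y\wedge\mathbb G_m$ has no cohomology in weights $\le w$. Hence $A$ vanishes in weights below $w$, and $Q_0(xe)=(Q_0x)e\ne0$.

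For $1\le i\le m$, the class $Q_{i-1}\cdots Q_0(xe)$ has weight $w+2^i-1-i$. If $Q_i$ kills it, then it is the image under $Q_i$ of a class of weight $w-i$, and so it is zero. By induction, the class
$$y=Q_{m-1}\cdots Q_0(xe)$$
satisfies $Q_my\ne0$.

The weight of $y$ is $2^m-2$, so $Q_my$ has weight $2^{m+1}-3$. Put $z=S^{2^{m+1}-1}y$. This class has the same degree as $Q_my$, and has weight $2^{m+1}-4$. We claim that
$$\tau z=Q_my,\qquad Q_iz=0\quad(0\le i\le m).\tag{2}$$

It suffices to prove (2) for the universal class $x$ on $\mathcal K$. By Lemma 3.4, we may check it after applying $\mathrm{cl}'$. In the classical Steenrod algebra, Milnor's product formula gives
$$Sq^{2^{m+1}-1}\,Q_{m-1}\cdots Q_0=Q_mQ_{m-1}\cdots Q_0.$$
By (M3) and Lemma 3.3, it follows that
$$\mathrm{cl}'(z)=Q_m^{\text{ét}}\cdots Q_0^{\text{ét}}\,\mathrm{cl}'(xe)=\mathrm{cl}'(Q_my).$$
This class is killed by $Q_0^{\text{ét}},\dots,Q_m^{\text{ét}}$, which proves (2).

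By (2) and Lemma 3.2, we have $z=Q_m\cdots Q_0z'$ for some $z'\in A$. The weight of $z'$ is
$$(2^{m+1}-4)-(2^{m+1}-2-m)=w-1.$$
So $z'=0$, and hence $Q_my=\tau z=0$. This is a contradiction. ∎

*Proof of Theorem D.* The quadric $P$ of $q$ contains a smooth subquadric $X$ of dimension $2^k-1$, and $\tilde{\mathcal X}_P$ is $X$-null. By Theorem 3.1 and (1), $H^k(F)=H^0(\mathcal X_P,\mathcal H^k)$.

It remains to see that every unramified class $\gamma$ on $P$ has equal pullbacks to $P\times P$. The generic fibre of the second projection is a rational variety over $F(P)$. So $\mathrm{pr}_1^*\gamma$ is constant on it. Evaluating at the diagonal point gives $\mathrm{pr}_1^*\gamma=\mathrm{pr}_2^*\gamma$. ∎

## 4. Rost summands

The results of this section are essentially known, through the methods of [V2], [V4], [OVV], [IV] and [Se]. We prove the precise statements that we need.

**Proposition 4.1.** *Let $X$ be a $\nu_n$-variety with no zero-cycle of odd degree. Then $H^{n+1}(F(X)/F)\ne0$ if and only if $X$ has a Rost summand. In that case:*

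(i) *$H^{n+1}(F(X)/F)=\{0,\alpha\}$, and $\alpha_L=0$ if and only if $X_L$ has a zero-cycle of odd degree;*

(ii) *$Q_0:\tilde H^{k+1,k-1}(\tilde{\mathcal X})\to\tilde H^{k+2,k-1}(\tilde{\mathcal X})$ is surjective for every $k$.*

*Proof.* Apply Lemma 3.2 to $A=\tilde H^{*,*}(\tilde{\mathcal X})$. Since $A$ vanishes in levels $\le1$ and $Q_i$ raises the level by $2^i$, the group $A_j$ vanishes in levels $\le2^j$. By exactness,
$$Q_j\text{ is injective on }A_j\text{ in levels}\le2^{j+1}\qquad(0\le j\le n).\tag{3}$$
This also holds over every extension of $F$. By (1) and (3), the map
$$\Theta=Q_{n-1}\cdots Q_0:\ H^{n+1}(F(X)/F)=A^{n+2,n}\to A^{2b+2,b}=H^{2b+1,b}(\mathcal X)$$
is injective. Its image consists of the classes killed by $Q_0,\dots,Q_{n-1}$.

Put $M=M(X)$. Let $\epsilon:M\to\mathcal X$ be the structure map and $\eta:\mathcal X\{b\}\to M$ the fundamental class.

*Suppose that $R$ is a Rost summand.* Then $\eta$ and $\epsilon$ induce maps $\mathcal X\{b\}\to R\to\mathcal X$. Their composite is zero, since it is a cohomology class of negative weight. Over every field where $X$ has a point, they form a split exact sequence. Hence there is a distinguished triangle
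$$\mathcal X\{b\}\xrightarrow{\iota}R\xrightarrow{\kappa}\mathcal X\xrightarrow{\mu}\mathcal X\{b\}[1].\tag{4}$$
If $\mu_L=0$, a retraction of $\iota_L$ gives a zero-cycle of odd degree on $X_L$. In particular $\mu\ne0$.

As $R$ is a summand of $M$, the group $H^{p,w}(R)$ vanishes if $p>2w$ or $p-w>b$. Therefore
$$H^{p,w}(\mathcal X)=\mu\cdot H^{p-2b-1,w-b}(\mathcal X)\quad\text{if }p>2w\text{ or }p-w>b.\tag{5}$$
It follows that $H^{2b+1,b}(\mathcal X)=\{0,\mu\}$, and that $H^{2w+1,w}(\mathcal X)=0$ for $w<b$. For $i<n$, applying (5) again gives
$$Q_i\mu\in\mu\cdot H^{2^{i+1}-1,2^i-1}(\mathcal X)=0.$$
So $\mu=\Theta(\alpha)$ for a nonzero class $\alpha$, and $H^{n+1}(F(X)/F)=\{0,\alpha\}$.

If $\alpha_L=0$, then $\mu_L=0$, so $X_L$ has a zero-cycle of odd degree. The converse follows from (1). This proves (i).

For (ii), let $x\in A$ have level 3. Then $Q_{n-1}\cdots Q_1x$ corresponds to a class of level $b+1$ on $\mathcal X$. By (5), this class is $\mu a$ with $a\in H^{w,w}(\mathcal X)=H^{w,w}(F)$ for some $w$. So it is killed by $Q_0$, and $Q_{n-1}\cdots Q_1Q_0x=0$. For $j\ge1$, the class $Q_{j-1}\cdots Q_0x$ has level $2^j+2\le2^{j+1}$. Hence (3) gives $Q_0x=0$, and so $x\in Q_0A$.

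*Conversely, let $0\ne\alpha\in H^{n+1}(F(X)/F)$.* Put $\mu=\Theta(\alpha)$, and define $R$ by the triangle (4). Since $H^{2b+1,b}(X)=0$, the map $\epsilon$ lifts to $f:M\to R$. Since $\epsilon\eta=0$, we have $f\eta=\lambda\iota$ for a unique $\lambda\in\mathbb F_2$.

We show that $\lambda=1$. Changing $f$ changes $\lambda$ by the degree of a zero-cycle. So we may compute $\lambda$ with any lift, over any extension where $\alpha$ stays nonzero. By (Q1), choose an extension $L$ where $\alpha$ is a nonzero symbol. Let $Y$ be the quadric of a $(2^n+1)$-dimensional subform of its Pfister form.

Since $\alpha_{L(X)}=0$, there is a rational map $X_L\dashrightarrow Y$. It has odd degree by (M6). So $X_L$ and $Y$ have the same Čech motive, and the graph gives a morphism $M_L\to M(Y)$ compatible with $\epsilon$ and $\eta$. By (M4), $Y$ has a Rost summand. By the first half of the proof, its triangle (4) is the one defined by $\mu_L\ne0$. The composite $M_L\to M(Y)\to R_L$ is then a lift with $\lambda=1$.

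Now apply the functor $D(N)=\underline{\mathrm{Hom}}(N,\mathbb F_2\{b\})\otimes\mathcal X$. It exchanges $\mathcal X$ and $\mathcal X\{b\}$. By Poincaré duality, it fixes $M$ and exchanges $\epsilon$ and $\eta$. We obtain a triangle
$$\mathcal X\{b\}\xrightarrow{D\kappa}DR\xrightarrow{D\iota}\mathcal X\to\mathcal X\{b\}[1]$$
and a map $g=f\circ Df:DR\to R$, with $g\circ D\kappa=\iota$ and $\kappa\circ g=D\iota$.

Over a field where $X$ has a point, both triangles split, so $g$ becomes an isomorphism. Hence $g$ is an isomorphism. It factors through $M$, so $R$ is a Rost summand. ∎

The following is a theorem of Izhboldin and Vishik.

**Corollary 4.2.** *Let $q$ be as in (M4), and write $\dim q-i_1(q)=2^{j-1}$. There is $\gamma\in H^j(F)$ such that, for every $L/F$, we have $H^j(L(q)/L)=\{0,\gamma_L\}$, and $\gamma_L=0$ if and only if $q_L$ is isotropic.*

*Proof.* A subform of dimension $2^{j-1}+1$ is isotropic over exactly the same fields as $q$. Apply (M4), Proposition 4.1 and Springer's theorem to its quadric. ∎

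## 5. Forms split by a $\nu_n$-variety

In §§5–6 we fix a $\nu_n$-variety $X$, put $d=n+1$ and $b=2^n-1$, and fix a nonzero class $\alpha\in H^d(F(X)/F)$. By (1), $X$ has no zero-cycle of odd degree, so Proposition 4.1 applies.

When $X$ is a quadric, the next lemma was proved differently by Scully [Sc, §3].

**Lemma 5.1.** *Let $K/F$ be an extension with $\alpha_K\ne0$. Let $\psi\in I^d(K)$ be anisotropic, with $e_d(\psi)=\alpha_K$ and $\psi_{K(X)}$ hyperbolic. Then $\dim\psi$ is an odd multiple of $2^d$.*

*Proof.* Write $\dim\psi=2c+2$. By (Q2), $c\ge b$. Let $P$ be the quadric of $\psi$. Over $\bar K$, let $h$ be its hyperplane class and $l_i$ the class of an $i$-dimensional linear subspace. We call a cycle over $\bar K$ *rational* if it comes from $K$.

The projector of the Rost summand acts on $\mathrm{Ch}(X_{\bar K})$ with image spanned by $1$ and a zero-cycle $z$ of odd degree. Take a maximal linear subspace of $P_{K(X)}$, close it up in $X\times P$, and apply this projector. We get a rational cycle
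$$u=1\times l_c+\varepsilon\, z\times h^{c-b},\qquad\varepsilon\in\mathbb F_2.$$

We claim that $\varepsilon=1$. Follow the generic splitting tower of $\psi$ to the first field $K'$ where the anisotropic dimension is at most $2^d$. By Theorem D, $\alpha_{K'}\ne0$. So the anisotropic part has dimension exactly $2^d$, and the Witt index is $c-b$. Let $Y$ be the quadric of this anisotropic part.

The standard decomposition of an isotropic quadric gives a correspondence that sends $l_{c-b}$ on $P$ to $l_0$ on $Y$. By Proposition 4.1(i), there is also a correspondence of odd multiplicity from $Y$ to $X_{K'}$. If $\varepsilon=0$, then $h^bu=1\times l_{c-b}$ is rational. Applying the two correspondences shows that $1\times l_0$ is $K'$-rational on $Y\times Y$. Its restriction to the diagonal is a zero-cycle of odd degree, contrary to Springer's theorem. So $\varepsilon=1$.

Now $h^bu=1\times l_{c-b}+z\times h^c$. Pairing $u$ and $h^bu$ along $X$ gives the rational projector
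$$l_c\times h^c+h^{c-b}\times l_{c-b}$$
on $P\times P$. By Rost nilpotence, it defines a summand of $M(P)$ whose Tate motives have weights $c-b$ and $c$.

Let $2^s$ be the largest power of 2 dividing $\dim\psi$. The last nonzero kernel form of an anisotropic excellent form of this dimension is similar to an $s$-fold Pfister form. So in the excellent quadric, each Tate motive of the middle weight $c$ is connected to another one at distance $2^{s-1}-1$. By (M5), $2^{s-1}-1=b$. Hence $s=d$. ∎

Call an extension $L/F$ **good** if $\alpha_L$ is a symbol, possibly zero. In that case let $\pi_L$ be the $d$-fold Pfister form with $e_d(\pi_L)=\alpha_L$. By uniqueness, these forms are compatible with field extensions. Every field $K(X)$ is good, and $\pi_{K(X)}$ is hyperbolic.

For $k>d$, a **$k$-approximation** over an extension $K/F$ is a form $\varphi\in I^d(K)$ such that $e_d(\varphi)=\alpha_K$ and
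$$\varphi_L-\pi_L\in I^k(L)\quad\text{for every good extension }L\text{ of }K.$$
This property depends only on $\varphi$ modulo $I^k(K)$, and it is preserved by field extensions. Any lift of $\alpha$ to $I^d(F)$ is a $(d+1)$-approximation.

**Lemma 5.2.** *Suppose $\alpha_K\ne0$. Let $\psi$ be an anisotropic $k$-approximation over $K$ with $\psi_{K(X)}$ hyperbolic and $\dim\psi>2^d$. Then $\dim\psi\ge2^k-2^d$. If equality holds, then Corollary 4.2 applies to $\psi$ with $j=k$.*

*Proof.* Let $\psi'$ over $K'$ be the last form of dimension greater than $2^d$ in the generic splitting tower of $\psi$. By Theorem D, $\alpha$ remains nonzero over $K'(\psi')$. So the next kernel form is similar to a $d$-fold Pfister form, and $\psi'$ has height two.

By Lemma 5.1, $\dim\psi'\ge3\cdot2^d$. Hence
$$i_1(\psi')\ge2^d>2^{d-1}=i_2(\psi').$$
So Corollary 4.2 applies, and gives an integer $j$ and a nonzero class $\gamma\in H^j(K')$. From $\dim\psi'-i_1(\psi')=2^{j-1}$ and $\dim\psi'-2i_1(\psi')=2^d$ we obtain
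$$\dim\psi'=2^j-2^d,\qquad j\ge d+2.$$

Choose $L/K'$ over which $\gamma$ is a nonzero symbol, with Pfister form $\sigma$. By (Q3), $a\sigma\cong\psi'_L\perp\theta$ for some scalar $a$ and some form $\theta$. Then $\theta\in I^d(L)$ has dimension $2^d$ and $e_d(\theta)=\alpha_L$. By (Q2), $L$ is good.

Therefore $\psi'_L\perp-\pi_L$ lies in $I^k(L)$. This form has dimension $2^j$. It is not hyperbolic, because $\psi'_L$ is anisotropic of dimension greater than $2^d$. By (Q2), $j\ge k$. So
$$\dim\psi\ge\dim\psi'\ge2^k-2^d,$$
and equality forces $\psi'=\psi$ and $j=k$. ∎

**Lemma 5.3.** *Suppose that a $k$-approximation $\varphi$ exists over $F$. Then for every $K/F$, each nonzero $x\in H^k(K)$ remains nonzero over some good extension of $K$.*

*Proof.* By (Q1), we may assume $x=e_k(\sigma)$ for an anisotropic Pfister form $\sigma$. Let $\psi$ be a form of least dimension $m$ in the class $\varphi_K+I^k(K)$. We use induction on $m$.

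If $m\le2^d$ or $\alpha_K=0$, then $K$ itself is good. Otherwise it suffices to show that $x_{K(\psi)}\ne0$, since $m$ decreases over $K(\psi)$.

Suppose $x_{K(\psi)}=0$. By (Q3), $a\sigma\cong\psi\perp\theta$ for some $a$ and $\theta$. Since $-\theta\equiv\psi$ modulo $I^k(K)$, minimality gives $2m\le2^k$. The form $\psi_{K(X)}$ lies in $I^k$, so it is hyperbolic by (Q2). Lemma 5.2 now gives
$$2^k\le m+2^d<2m\le2^k,$$
a contradiction. ∎

## 6. Proof of Theorem A

**Proposition 6.1.** *For every $k>d$ there is a $k$-approximation over $F$.*

*Proof.* We know this for $k=d+1$. Given a $k$-approximation $\varphi$, we construct a $(k+1)$-approximation.

*Step 1: we may assume that $\varphi_{F(X)}\in I^{k+1}$.*

We have $\varphi_{F(X)}\in I^k$. Put $\beta=e_k(\varphi_{F(X)})$. Since $\varphi$ is defined over $F$, this class is unramified and has equal pullbacks to $F(X\times X)$. So $\beta\in H^0(\mathcal X,\mathcal H^k)$. By Proposition 4.1(ii), its image in (1) is $o(\beta)=Q_0x$ for some
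$$x\in\tilde H^{k+1,k-1}(\tilde{\mathcal X})\subset H^k(F).$$

Let $L$ be good. Then $\beta_{L(X)}$ comes from $e_k(\varphi_L-\pi_L)\in H^k(L)$. Hence $Q_0x_L=0$, and so $x_L=0$ by (3). By Lemma 5.3, $x=0$.

Thus $\beta$ comes from $e_k(\xi)$ for some $\xi\in I^k(F)$. Replace $\varphi$ by $\varphi-\xi$.

For $K/F$, call $\gamma\in H^k(K)$ an *error class* if
$$\gamma_L=e_k(\varphi_L-\pi_L)\quad\text{for every good extension }L\text{ of }K.$$
It suffices to find an error class over $F$. Indeed, subtracting from $\varphi$ a lift of this class to $I^k(F)$ gives a $(k+1)$-approximation.

Let $F=F_0\subset\dots\subset F_r=E$ be the generic splitting tower of $\varphi$, stopped at the first field where $\psi=(\varphi_E)_{\rm an}$ has dimension at most $2^k$. Each step is the function field of a form of dimension greater than $2^k$. By Theorem D, $\alpha_E\ne0$.

*Step 2: there is an error class over $E$.*

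By Step 1 and (Q2), $\psi_{E(X)}$ is hyperbolic. By Lemmas 5.1 and 5.2, $\dim\psi$ is either $2^d$ or $2^k-2^d$.

If $\dim\psi=2^d$, then $E$ is good, and $e_k(\varphi_E-\pi_E)$ is an error class.

Otherwise $\dim\psi=2^k-2^d>2^d$. By Lemma 5.2, Corollary 4.2 gives a class $\gamma\in H^k(E)$ attached to $\psi$. Let $L/E$ be good. The form $\Gamma=\psi_L\perp-\pi_L$ lies in $I^k(L)$ and has dimension $2^k$.

- If $\psi_L$ is isotropic, then $\Gamma$ is hyperbolic by (Q2). So $e_k(\Gamma)=0=\gamma_L$.
- If $\psi_L$ is anisotropic, then $\Gamma$ is not hyperbolic, but it becomes hyperbolic over $L(\psi)$. By (Q2), $e_k(\Gamma)$ is a nonzero element of $H^k(L(\psi)/L)$. So it equals $\gamma_L$.

Thus $\gamma$ is an error class.

*Step 3: error classes descend along the tower.*

Let $K\subset K(P)$ be one step of the tower, and let $\gamma'$ be an error class over $K(P)$. Its two pullbacks to $K(P\times P)$ agree over every good extension $L$ of that field, since both become $e_k(\varphi_L-\pi_L)$. By Lemma 5.3, they are equal.

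Let $\Delta\subset P$ be a prime divisor. Taking residues of the two pullbacks along $\Delta\times P$ shows that the residue of $\gamma'$ at $\Delta$ dies over $K(\Delta)(P)$. This extension of $K(\Delta)$ is purely transcendental, so the residue is zero. Hence $\gamma'$ is unramified. By Theorem D, it comes from some $\gamma\in H^k(K)$.

If $L/K$ is good, then $\gamma_L$ and $e_k(\varphi_L-\pi_L)$ agree over $L(P)$. By Theorem D, they agree over $L$. So $\gamma$ is an error class over $K$. Repeating this gives an error class over $F$. ∎

*Proof of Theorem A.* The variety $X$, the class $\alpha$ and the relation $\alpha_{F(X)}=0$ are defined over a finitely generated subfield. So we may assume that $F$ is finitely generated over its prime field.

Then $I^k(F(\sqrt{-1}))=0$ for large $k$. Hence there is $k_0>d$ such that, for $k\ge k_0$, the group $I^k(F)$ is torsion-free and $I^{k+1}(F)=2I^k(F)$ [EKM, §35].

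Let $\Omega$ be the space of orderings of $F$, which may be empty. The kernel of the total signature is torsion. For each continuous $g:\Omega\to\mathbb Z$ and all large $m$, the function $2^mg$ is the signature of an element of $I^m(F)$ [EKM, §31]. It follows that
$$\mathrm{sgn}:I^k(F)\to C(\Omega,2^k\mathbb Z)\quad\text{is bijective for }k\ge k_0.\tag{6}$$

Each real closure $F_\omega$ is good. Let $g(\omega)$ be the signature of $\pi_{F_\omega}$. It is $0$ or $2^d$ according as $\alpha_{F_\omega}$ is zero or not, so $g$ is continuous. The signature of any $k$-approximation is congruent to $g$ modulo $2^k$.

By Proposition 6.1 and (6), for each $k\ge k_0$ there is a $k$-approximation $\varphi_k$ with signature exactly $g$. The construction in Proposition 6.1 changes a $k$-approximation only by elements of $I^k(F)$. So we can choose these forms successively with $\varphi_{k+1}-\varphi_k\in I^k(F)$. By (6), they all have the same Witt class.

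Let $\psi$ be the anisotropic form in this class. It is a $k$-approximation for every $k>d$. Hence $\psi_{F(X)}\in\bigcap_kI^k(F(X))=0$. Applying Lemma 5.2 with $k$ large gives $\dim\psi\le2^d$. By (Q2), $\psi$ is similar to a Pfister form. So $\alpha=e_d(\psi)$ is a symbol. ∎

## 7. Proofs of Theorems B and C

*Proof of Theorem B.* (a) Let $0\ne\alpha\in H^{n+1}(F(q)/F)$, and let $X$ be the quadric of a subform of dimension $2^n+1$. The extension $F(X)(q)/F(X)$ is purely transcendental, so $\alpha_{F(X)}=0$. By Theorem A, $\alpha=e_{n+1}(\pi)$ for an anisotropic Pfister form $\pi$. This form is hyperbolic over $F(q)$. By (Q3), $q$ is a neighbour of $\pi$.

(b) Corollary 4.2 gives a nonzero class in $H^j(F(q)/F)$, where $\dim q-i_1(q)=2^{j-1}$. Since $0<i_1(q)\le\frac12\dim q$, we have $j=n+1$. Now apply (a).

(c) We follow the reduction in [IV]. Here $i_1(q)=\dim q-2^n>2^{n-2}$. Every higher kernel form has dimension at most $2^{n+1}-\dim q<3\cdot2^{n-2}$. By Hoffmann's bound, recalled in §1, such a form has first Witt index at most $2^{n-2}$. Now apply (b). ∎

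*Proof of Theorem C.* We may assume that $F$ is perfect. Put $R=N\{-j\}$. This motive is indecomposable, also over extensions of odd degree, because an anisotropic quadric has no Tate summand. We use two known descriptions of $R$.

- By [Vi1, §4] and [KM], $b=2^n-1$ for some $n$. Moreover, over some field $K$ in the generic splitting tower of the given quadric, $R_K$ is a Rost summand of an anisotropic quadric $Y$ of dimension $b$.
- By [Ka2], $R$ is the upper motive of a projective homogeneous variety $Z$ over $F$. By [Ka3, §5], the canonical 2-dimension of $Z$ is the dimension $b$ of its upper motive.

In particular, $R_L$ splits if and only if $Z_L$ has a zero-cycle of odd degree.

*Construction of a $\nu_n$-variety.* By the definition of canonical 2-dimension, $b$ is the least dimension of a closed subvariety $X'\subset Z$ that has a point of odd degree over $F(Z)$. For such a minimal $X'$, this point lies over the generic point of $X'$.

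Gabber's theorem [ILO, Exposé X] gives an alteration $X\to X'$ of odd degree, with $X$ smooth and projective. Then $X$ maps to $Z$ and has a point of odd degree over $F(Z)$. Since $Z$ is geometrically integral, the field of constants $F'$ of $X$ has odd degree over $F$. We regard $X$ as a geometrically integral variety over $F'$.

There are correspondences of odd multiplicity in both directions between $X$ and $Z_{F'}$. They give a composite $R_{F'}\to M(X)\to R_{F'}$ that is not nilpotent. It is therefore invertible, since $R_{F'}$ is an indecomposable summand of the motive of a projective homogeneous variety. So $R_{F'}$ is a Rost summand of $X$.

Over the perfect closure of $KF'$, neither $X$ nor $Y$ has a zero-cycle of odd degree, and $X$ has one over the function field of $Y$. By Gabber's theorem again, there is a smooth projective variety $W$ with a map of odd degree to $Y$ and a rational map to $X$. Applying (M6) to both maps shows that $X$ is a $\nu_n$-variety.

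By Proposition 4.1 and Theorem A, there is an anisotropic $(n+1)$-fold Pfister form $\pi'$ over $F'$ such that $\pi'_L$ is hyperbolic if and only if $R_L$ splits.

*Descent to $F$.* We use a transfer argument as in [Ro]. Over each factor of $F'\otimes_FF'$, the two images of $\pi'$ have the same splitting fields, because $R$ is defined over $F$. By (Q3), they are isometric.

Since $[F':F]$ is odd, there is a Scharlau transfer $s_*:W(F')\to W(F)$ with $s_*\langle1\rangle=\langle1\rangle$. Base change and the projection formula give $(s_*\pi')_{F'}=\pi'$ in $W(F')$. Put $\pi=(s_*\pi')_{\rm an}$. By Springer's theorem, $\pi_{F'}\cong\pi'$, the form $\pi$ represents 1, and $\pi$ is hyperbolic over $F(\pi)$. So $\pi$ is a Pfister form.

Finally, $Z$ and the quadric of $\pi$ each have a zero-cycle of odd degree over the function field of the other. Their upper motives are therefore isomorphic. Hence $R$ is the Rost motive of $\pi$. ∎
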